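\documentclass{amsart}
\usepackage{amssymb,enumerate,fullpage}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{mtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\newtheorem*{notationx}{Notation}
\numberwithin{equation}{section}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}

\begin{document}

\title{Generic ergodicity for smooth conservative maps with a dominated splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{ergodicity, dominated splitting, generic properties, random perturbations}
\subjclass[2020]{37A25, 37C20, 37D30}

\begin{abstract}
Among the $C^\infty$ volume-preserving diffeomorphisms with a dominated splitting, the ergodic ones are shown to form a dense $G_\delta$ set in the $C^\infty$ topology. No subbundle is assumed to be uniformly expanded or contracted.
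\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the ergodicity of typical diffeomorphisms preserving a smooth probability measure $\mu$ on a closed connected manifold $M$ of dimension $d\ge2$. We ask how much hyperbolicity is needed to make ergodicity generic.

The answer depends on the topology. In weak topologies none is needed. Ergodicity is generic among homeomorphisms \cite{OU}, among $C^1$ diffeomorphisms of positive entropy \cite{ACW1}, and, according to a recent preprint, among all $C^1$ diffeomorphisms \cite{C1}. In the $C^\infty$ topology, on the other hand, KAM theory gives open sets of nonergodic maps \cite{Yoc}, so some hypothesis is necessary.

A natural hypothesis is domination. A map $f$ has a \emph{dominated splitting} if there are a continuous $Df$-invariant splitting $TM=E\oplus F$, with both bundles nonzero, and constants $C,c>0$ such that
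\[
|Df^n(x)u|\le Ce^{-cn}|Df^n(x)v|
\]
for all $n\ge0$ and all unit vectors $u\in E_x$, $v\in F_x$. This is an open condition, and it is necessary for ergodicity to persist under $C^1$-small perturbations \cite{BDP,ACW2}. For converse statements in the $C^1$ topology, see \cite{ACW1,ACW2,RH}.

In smoother topologies, the literature has concentrated on the smaller class of partially hyperbolic maps, following the conjectures of Pugh and Shub \cite{PS}. Stable ergodicity is $C^r$-dense when the center is one-dimensional \cite{RRU}, and in classes satisfying coherence, bunching or pinching conditions \cite{HS,LP,LZ}. These results rest on the strong stable and unstable foliations, through accessibility and the Hopf argument \cite{BW}. A dominated splitting need not come with any such foliation.

\begin{example}
\textbf{Deformed automorphisms of $\mathbb T^4$.} Take a hyperbolic automorphism with two-dimensional stable and unstable spaces, and deform it near some fixed points, keeping the volume and a pair of invariant cone fields. Bonatti and Viana \cite{BV} obtained in this way maps with no uniformly expanded or contracted invariant subbundle. Tahzibi \cite{Ta} proved stable ergodicity for such maps, under conditions ensuring that typical orbits see mostly the original hyperbolicity. The deformation can be continued well beyond these conditions without losing the cones. The signs of the intermediate Lyapunov exponents are then unknown, and there are no strong foliations to fall back on.
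\end{example}

We prove that \emph{a $C^\infty$-generic volume-preserving diffeomorphism with a dominated splitting is ergodic} (Theorem~\ref{t:global}). There is no condition on the dimensions of the bundles, on their integrability, or on Lyapunov exponents. We do not prove that the ergodic maps contain an open dense set.

The proof uses no invariant manifolds. In Section~\ref{s:random} we perturb the map at random, once and for all, at every scale. The perturbed map forgets the fine details of an initial distribution in logarithmic time, and this leaves only finitely many ergodic components. In Section~\ref{s:generic} we show that one further local perturbation lowers their number.

Several ingredients come from elsewhere. Tsujii \cite{Ts} used random perturbations to obtain finiteness of physical measures for partially hyperbolic surface endomorphisms. Perturbing an orbit at a point far from its other points, and the difficulty caused by close returns, are central in the work of Kaloshin and Hunt \cite{KH}. We also use the volume hyperbolicity observed in \cite{BFP}, Lempel--Ziv coding \cite{ZL}, the matrix Bernstein inequality \cite{Tr} and Yomdin's reparametrizations \cite{Yom}.

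\begin{notationx}
We fix a Riemannian metric with volume $\mu$ and use the following conventions.
\begin{enumerate}
\item $\|\cdot\|$ is the $L^2(\mu)$ norm or an operator norm. The positive constants $C,c$ may change from line to line.
\item For a map $g$, we write $x_t=g^tx$ and $B_n(x,\varepsilon)=\{y: d(x_t,y_t)\le\varepsilon,\ 1\le t\le n\}$. The dimension of the space of $g$-invariant functions in $L^2(\mu)$ is denoted by $n(g)$.
\item The scales $\delta,\rho,\eta$ are negative powers of $2$. Cutting $M$ into bi-Lipschitz cubes and subdividing, we fix nested partitions $\cP_\delta$. Each element has diameter at most $C\delta$ and contains a ball of radius $\delta/C$, and the $\varepsilon$-neighborhood of the union of the boundaries has measure at most $C\varepsilon/\delta$. A \emph{$\delta$-set} is a union of elements of $\cP_\delta$, and $E_\delta$ is conditional expectation on $\cP_\delta$.
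\end{enumerate}
\end{notationx}

\section{Randomly perturbed maps}\label{s:random}

\subsection{Results}
Fix $f\in\Diff^\infty_\mu(M)$ with a dominated splitting. Domination will be used only through the next lemma.

\begin{lemma}\label{l:geom}
There are a $C^1$ neighborhood $\cU$ of $f$ in $\Diff^1_\mu(M)$ and constants $\Lambda\ge2$ and $\alpha,\varepsilon_0,C>0$ such that, for $g\in\cU$, the maps $g^{\pm1}$ are $\Lambda$-Lipschitz and the following hold for all $x\in M$ and $n\ge1$.
\begin{enumerate}[(a)]
\item $\mu(B_n(x,\varepsilon_0))\le Ce^{-\alpha n}$.
\item If $T:\mathbb R^d\to T_xM$ is linear and $\|Dg^nT\|,\|Dg^{-n}T\|\le1$, then the two smallest singular values of $T$ are at most $Ce^{-\alpha n}$.
\end{enumerate}
\end{lemma}

Fix an integer
\begin{equation}\label{e:r}
r\ge\max\{2,\ 16d\alpha^{-1}\log\Lambda\}
\end{equation}
and a finite atlas of volume-preserving $1.1$-bi-Lipschitz charts. For each $\rho\le\rho_0$, choose a maximal $\rho/5$-separated subset of $M$, and around each of its points a ball $b$ of radius $\rho$ in one of the charts. We call these the \emph{kick balls}, and write $\lambda b$ for the concentric ball of radius $\lambda\rho$. The kick balls of radius $\rho$ can be divided into $J$ \emph{layers} of pairwise disjoint balls, with $J$ independent of $\rho$.

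For $v\in\mathbb R^d$ with $|v|\le\rho^{r+1}$, the \emph{kick} $h_{b,v}$ is the time-one map of the divergence-free vector field
\[
X_i(y)=\frac1{d-1}\sum_j\partial_j\big(\chi(y/\rho)(v_iy_j-v_jy_i)\big).
\]
Here $y$ is the coordinate centered at $b$, and $\chi$ is a fixed smooth function supported in the unit ball and equal to $1$ for $|y|\le0.9$. The kick preserves $\mu$, is supported in $b$, equals translation by $v$ on $\frac34b$, and is within $C\rho$ of the identity in $C^r$.

Choose the vectors $v_b$ independently and uniformly in $\{|v|\le\rho^{r+1}\}$. Let $H$ be the composition of all the $h_{b,v_b}$, layer by layer, with larger radii acting first. Since $\sum\rho<\infty$, this composition converges in $C^r$ and is within $C\rho_0$ of the identity. We fix $\rho_0$ and a $C^r$-open neighborhood $\cV$ of $f$ in $\Diff^\infty_\mu(M)$, both small enough that
\[
g=H\circ f_0\in\cU\qquad\text{for all } f_0\in\cV \text{ and all values of the } v_b .
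\]

\begin{definition}
A set $D$ is \emph{$(K,s)$-regular} if for every $\delta$ there is a $\delta$-set $D^\delta$ with $\mu(D\triangle D^\delta)\le K\delta^s$.
\end{definition}

\begin{mtheorem}\label{t:finite}
There is $s>0$ such that for every $f_0\in\cV$, almost surely, $g=H\circ f_0$ has finitely many ergodic components, and they are $(K,s)$-regular for some $K$.
\end{mtheorem}

\subsection{Outline of proof}
We say that an event depending on $\delta$ has \emph{overwhelming probability} if its probability is at least $1-\exp(-\delta^{-c})$ for some $c>0$ and all small $\delta$, uniformly in $f_0\in\cV$. Put
\[
K_0=\max\{1,(4d+4)/\alpha\},\qquad N(\delta)=\lceil K_0\log(1/\delta)\rceil .
\]
There are two probabilistic estimates. The first says that every element of $\cP_\delta$ is spread thinly by time $N(\delta)$. It will be important that $K_0$ does not depend on the exponent $\gamma$ below.

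\begin{proposition}\label{p:spread}
For every $\gamma\in(0,1)$ there is $\gamma'\in(0,1)$ such that, with overwhelming probability,
\begin{equation}\label{e:spread}
\mu(P\cap g^{-n}Y)\le\mu(P)\big(\delta^{\gamma'}+\delta^{-\gamma}\mu(Y)\big)
\end{equation}
for all $P\in\cP_\delta$, all $\delta$-sets $Y$, and all $n$ with $N(\delta)\le|n|\le\log^2(1/\delta)$.
\end{proposition}

The second says that an almost invariant function at scale $\delta$ is almost constant at a much larger scale.

\begin{proposition}\label{p:smooth}
There is $C_0$ with the following property. For every integer $\Gamma\ge1$ there is $s_0\in(0,1)$ such that, with overwhelming probability for $\delta=\bar\delta^{\,\Gamma}$,
\begin{equation}\label{e:smooth}
\|w-E_{\bar\delta}w\|^2\le C_0\big(\|w\circ g^{N(\delta)}-w\|^2+\|w\circ g^{-N(\delta)}-w\|^2\big)+\delta^{s_0}
\end{equation}
for all $\cP_\delta$-measurable $w:M\to[0,1]$.
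\end{proposition}

Fix an integer $K_1$ such that $\Lambda^{N(\delta)}\delta^{K_1}\le\delta^3$ for small $\delta$, and an integer $p\ge16C_0$. Let $\Gamma=K_1^p$, let $s_0$ be given by Proposition~\ref{p:smooth}, and put $s=s_0/K_1$.

Call $g\in\cU$ \emph{$\delta_0$-tame} if, at all scales $\delta<\delta_0$, it satisfies \eqref{e:spread} for $\gamma=s/4$ and $n=N(\delta)$, and satisfies \eqref{e:smooth} for this $\Gamma$, with the errors $\delta^{\gamma'}$ and $\delta^{s_0}$ doubled. The factor $2$ leaves room for a later perturbation.

\begin{lemma}\label{l:tame}
Let $g$ be $\delta_0$-tame.
\begin{enumerate}[(a)]
\item Every $g$-invariant set is $(K,s)$-regular, with $K=K(\delta_0)$.
\item For every $K$ there is $m_0=m_0(K,\delta_0)>0$ such that each $(K,s)$-regular set $D$ with $\mu(D)<m_0$ satisfies $\mu(D\setminus g^{-1}D)\ge\mu(D)^2$.
\end{enumerate}
\end{lemma}

Theorem~\ref{t:finite} follows from these statements. By the two propositions and the Borel--Cantelli lemma, $g$ is almost surely $\delta_0$-tame for some $\delta_0$. By Lemma~\ref{l:tame}, its invariant sets are regular, and those of positive measure have measure at least $m_0$. \hfill$\blacksquare$

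\subsection{Details of proof}
We begin with the deterministic statements.

\begin{proof}[Proof of Lemma~\ref{l:geom}]
Maps $g$ that are $C^1$-close to $f$ have dominated splittings $E\oplus F$ close to that of $f$, with uniform constants and angles. As $g$ preserves volume, $|\det Dg^n|_E|\cdot|\det Dg^n|_F|$ is bounded above and below. Domination gives
\[
|\det Dg^n|_F|^{1/\dim F}\ge ce^{cn}|\det Dg^n|_E|^{1/\dim E}.
\]
Hence, as in \cite{BFP}, the determinants of $Dg^n|_F$ and $Dg^{-n}|_E$ grow exponentially, and so do their norms.

(a) Choose a continuous cone field around $F$, transverse to $E$ and strictly invariant under $Df$ \cite{Go}. Work in exponential charts along the orbit of $x$. If $\cU$ and $\varepsilon_0$ are small, two points of the $\varepsilon_0$-ball whose difference lies in the cone have images whose difference lies in the cone.

Slice $g(B_n(x,\varepsilon_0))$ by planes parallel to $F_{x_1}$. The image of a slice under $g^{n-1}$ lies in a Lipschitz graph over a bounded part of $F_{x_n}$, so it has bounded volume. The Jacobian of $Dg^{n-1}$ on a plane in the cone is comparable to its Jacobian on $F$, as one sees by projecting along $E$. Thus each slice has exponentially small volume, and Fubini's theorem gives (a).

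(b) There is a unit linear form $\xi$ on $F_x$ with $|Dg^nv|\ge\|Dg^n|_F\|\,|\xi(v)|$. Extend it by zero on $E_x$. Then $\|\xi\circ T\|\le Ce^{-\alpha n}$ for a suitable $\alpha$. Using $g^{-n}$, we get a second such form, which vanishes on $F_x$. The two forms are uniformly independent, so $T^*$ has norm at most $Ce^{-\alpha n}$ on a two-dimensional space.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:tame}]
(a) Let $\varphi$ be the indicator of an invariant set. Put
\[
\delta_j=2^{-K_1^j},\qquad \varphi_j=E_{\delta_j}\varphi,\qquad e_j=\|\varphi_{j+1}-\varphi_j\|\qquad(j\ge1).
\]
Let $n=\pm N(\delta_j)$ and $u=\varphi_j\circ g^n-\varphi_j$. The image under $g^n$ of an element of $\cP_{\delta_{j+1}}$ has diameter at most $C\delta_j^3$. So $u$ is constant on each such element, except for a family of total measure at most $C\delta_j^2$. By invariance, $u=\psi-\psi\circ g^n$ with $\psi=\varphi-\varphi_j$. Therefore
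\[
\|u\|^2=2\langle u,\psi\rangle=2\langle u,\varphi_{j+1}-\varphi_j\rangle+2\langle u,\varphi-\varphi_{j+1}\rangle\le2\|u\|e_j+C\delta_j^2,
\]
and $\|u\|^2\le4e_j^2+C\delta_j^2$. For large $j$, \eqref{e:smooth} with $w=\varphi_j$ now reads
\[
e_{j-p}^2+\dots+e_{j-1}^2\le8C_0e_j^2+C\delta_j^{s_0}.
\]
Sum over $j\ge k$. Each $e_i^2$ with $i\ge k$ appears $p\ge16C_0$ times on the left, and $\sum e_i^2<\infty$. It follows that $\|\varphi-\varphi_k\|^2=\sum_{i\ge k}e_i^2\le C\delta_k^{s_0}$. Hence $\|\varphi-E_\delta\varphi\|^2\le C(\delta_0)\delta^s$ for all $\delta$, and $\{E_\delta\varphi>\frac12\}$ is the required $\delta$-set.

(b) We may assume $\mu(D)>0$. Choose $\delta$ with $\delta^s$ comparable to $\mu(D)^2$, and let $N=N(\delta)$. Summing \eqref{e:spread} over $P\subset D^\delta$, with $Y=D^\delta$, gives
\[
\mu(D\cap g^{-N}D)\le C\mu(D)\big(\delta^{\gamma'}+\mu(D)^{1/2}\big)\le\tfrac12\mu(D)
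\]
if $\mu(D)$ is small. Hence $\mu(D\setminus g^{-1}D)\ge\mu(D)/(2N)\ge\mu(D)^2$.
\end{proof}

Next we show that most orbits keep visiting new places. Given a finite set $X$ and $R>0$, call a time $t\ge1$ \emph{$(X,R)$-fresh} for $x$ if $x_t$ is at distance more than $R$ from $X\cup\{x_1,\dots,x_{t-1}\}$.

\begin{lemma}\label{l:count}
Given $\varepsilon,\kappa>0$, there are $m\in\mathbb N$ and $\theta\in(0,\frac14)$ such that the following holds for small $R$ and all $g\in\cU$. If $\log(1/R)\le n\le R^{-\theta}$ and $\#X\le R^{-\theta}$, then the set of points with at most $n/m$ $(X,R)$-fresh times in $[1,n]$ is covered by at most $e^{\kappa n}$ sets $B_n(\cdot,\varepsilon)$.
\end{lemma}

\begin{proof}
Let $k=\lfloor\log(1/R)/(2\log\Lambda)\rfloor$, and fix a partition of $M$ into $C_\varepsilon$ sets of diameter at most $\varepsilon/2$. We encode an orbit, starting at $t=1$. If $t$ is fresh, record the element containing $x_t$ and pass to $t+1$. Otherwise record a point of $X$, or an earlier time, whose position is within $R$ of $x_t$, and pass to $t+k$.

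If $x$ and $y$ have the same code, induction on $t$ gives $d(x_t,y_t)\le\varepsilon/2+2t\Lambda^kR\le\varepsilon$ for $t\le n$. The number of codes of the points in question is at most
\[
\sum_{i\le n/m}\binom ni C_\varepsilon^{\,i}\,(2R^{-\theta})^{n/k+1}.
\]
This is less than $e^{\kappa n}$ if $m$ is large, $\theta$ is small and $R$ is small.
\end{proof}

We turn to the dependence of orbits on the kicks. Let $h$ be the product of the kicks in one layer of radius $\rho$, and write
\begin{equation}\label{e:factor}
g=G_1\circ h\circ G_2 .
\end{equation}
The maps $G_i$ preserve volume and do not depend on the variables of this layer. The map $G_1$ is $2$-bi-Lipschitz and moves points by at most $C\rho^{r+1}$. For a ball $b$ of the layer, this has two consequences:
\begin{enumerate}[(i)]
\item if $gx\notin2b$, then changing $v_b$ does not change $gx$;
\item if $gx\in\frac14b$, then as $v_b$ varies, $gx=G_1(G_2x+v_b)$ stays in $\frac12b$.
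\end{enumerate}

\begin{lemma}\label{l:private}
For $l=1,\dots,q$, fix a point $x^l$, times $1\le\tau_l\le t_l$, a radius $\rho^{(l)}\le\rho_0$, and a measurable family of sets $Y_l(x)$, $x\in M$, of measure at most $y_l$. Let $\mathcal E$ be the event that, for every $l$,
\begin{enumerate}[(a)]
\item $x^l_{\tau_l}$ is at distance more than $10\rho^{(l)}$ from every $x^k_t$ with $1\le t\le t_k$ and $(k,t)\ne(l,\tau_l)$;
\item $x^l_{t_l}\in Y_l(x^l_{\tau_l-1})$.
\end{enumerate}
Then $\PP(\mathcal E)\le\prod_l Cy_l(\rho^{(l)})^{-d(r+1)}$.
\end{lemma}

\begin{proof}
For a tuple $\mathbf b=(b_l)$ of kick balls of radii $\rho^{(l)}$, let $\mathcal E_{\mathbf b}$ be the part of $\mathcal E$ where $x^l_{\tau_l}\in\frac14b_l$ for all $l$. These events cover $\mathcal E$. If $\mathcal E_{\mathbf b}$ is nonempty, the balls $2b_l$ are disjoint. Condition on all variables other than the $v_{b_l}$, and let $\mathcal F_{\mathbf b}$ be the event that $\mathcal E_{\mathbf b}$ holds for some values of the $v_{b_l}$. Let $\bar g$ be the map with these $q$ vectors set to zero.

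On $\mathcal F_{\mathbf b}$, by (i), the point $x^l_{\tau_l-1}$ does not depend on these vectors. By (i) and (ii), $x^l_{\tau_l}=\Psi_l(v_{b_l})\in\frac12b_l$, where $\Psi_l$ is injective and preserves volume. On $\mathcal E_{\mathbf b}$ we also have $x^l_{t_l}=\bar g^{\,t_l-\tau_l}\Psi_l(v_{b_l})$. Hence
\[
\PP(\mathcal E_{\mathbf b})\le\PP(\mathcal F_{\mathbf b})\prod_l Cy_l(\rho^{(l)})^{-d(r+1)}.
\]
Since $\mathcal F_{\mathbf b}$ forces $x^l_{\tau_l}\in b_l$ for all $l$, at most $J^q$ of the events $\mathcal F_{\mathbf b}$ occur at once. Summing over $\mathbf b$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:spread}]
Take $m,\theta$ from Lemma~\ref{l:count} with $\varepsilon=\varepsilon_0$ and $\kappa=\alpha/2$. Choose $\rho$ comparable to $\delta^{\gamma/(2d(r+2)^m)}$, and set
\[
\rho_1=\rho,\qquad \rho_{i+1}=\rho_i^{r+2},\qquad \beta=\rho^{\theta/10},\qquad q=\lfloor1/\beta\rfloor .
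\]
Then $\rho_m^{-d(r+1)}\le C\delta^{-\gamma/2}$. Call two points \emph{$i$-close} if their distance is at most $10\rho_i$. Fix $P\in\cP_\delta$ and a positive $n$ in the stated range, and let $\mu_P$ be normalized volume on $P$. By the orbit of $x$ we mean $x_1,\dots,x_n$.

Fix a maximal $\rho$-separated subset of $M$. For a probability measure $\lambda$, let $X(\lambda)$ consist of those points $\xi$ of this subset for which the orbit of a $\lambda$-random point comes within $11\rho$ of $\xi$ with probability at least $\beta/(4q^2)$. Then $\#X(\lambda)\le Cnq^2/\beta\le\rho^{-\theta/2}$. Moreover,
\begin{equation}\label{e:unpopular}
d(y,X(\lambda))>\rho\quad\Longrightarrow\quad\lambda\{x:\ x_t\text{ is $1$-close to $y$ for some }1\le t\le n\}<\frac\beta{4q^2}.
\end{equation}

\smallskip\noindent\emph{First returns are rarely very close.}
Let $Z$ be the set of $x\in P$ for which there are $i<m$ and $1\le\tau<t\le n$ such that
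\begin{itemize}
\item $d(x_\tau,X(\mu_P))>\rho$;
\item no other point among $x_1,\dots,x_{t-1}$ is $i$-close to $x_\tau$;
\item $x_t$ is $(i+1)$-close to $x_\tau$.
\end{itemize}
For each $x\in Z$ choose such data measurably, and call $x_\tau$ its marked point.

Suppose $g$ is such that $\mu_P(Z)\ge\beta$, and sample $q$ points independently from $\mu_P$. By \eqref{e:unpopular}, with probability at least $\beta^q/2$ they all lie in $Z$ and no marked point is $1$-close to the orbit of another sample.

Now fix the samples instead, and let $g$ be random. The last condition in the definition of $Z$ puts $x_{t-1}$ within $10\Lambda\rho_{i+1}$ of $x_{\tau-1}$. Apply Lemma~\ref{l:private} with radii $\rho_i$ and final times $t-1$, and sum over the choices of $(i,\tau,t)$ for each sample. The configuration just described has probability at most $(Cmn^2\rho^d)^q$. By Fubini's theorem,
\[
\PP\big(\mu_P(Z)\ge\beta\big)\le2(Cmn^2\rho^d/\beta)^q\le2^{-q}.
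\]

\smallskip\noindent\emph{The remaining orbits spread.}
Fix $P'\in\cP_\delta$ and let $W=(P\setminus Z)\cap g^{-n}P'$. Suppose $g$ is such that
\begin{equation}\label{e:heavy}
\mu_P(W)>\delta^{-\gamma}\mu(P').
\end{equation}
Let $\lambda$ be normalized volume on $W$ and $X=X(\mu_P)\cup X(\lambda)$. By Lemmas~\ref{l:count} and~\ref{l:geom}(a), all points outside a set of measure $Ce^{-\alpha n/2}\le\delta^{2d+1}$ have more than $n/m$ $(X,20\rho)$-fresh times. These points form a subset $W'$ of $W$ with at least half of its measure.

Let $x\in W'$. The $10\rho$-balls around its fresh points are disjoint. So there is a fresh time $\tau$ such that fewer than $m$ points of the orbit are $1$-close to $x_\tau$. We claim that no other point of the orbit is $m$-close to $x_\tau$. Otherwise, for $1\le i\le m$, let $t_i$ be the first time after $\tau$ at which the orbit is $i$-close to $x_\tau$. Since $x\notin Z$, we have $t_1<t_2<\dots<t_m$, contrary to the choice of $\tau$. Mark this point $x_\tau$.

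Sample $q$ points from $\mu_P$ again. By \eqref{e:unpopular}, with probability at least $\frac12(\frac12\delta^{-\gamma}\mu(P'))^q$ they all lie in $W'$ and no marked point is $1$-close to the orbit of another sample. For fixed samples and random $g$, Lemma~\ref{l:private}, with radius $\rho_m$ and target $P'$, bounds the probability of such a configuration by $(Cn\mu(P')\delta^{-\gamma/2})^q$. So \eqref{e:heavy} has probability at most $2(Cn\delta^{\gamma/2})^q\le2^{-q}$.

The number of triples $(P,P',n)$ is polynomial in $1/\delta$. Hence, with overwhelming probability, $\mu_P(g^{-n}Y)\le\beta+\delta^{-\gamma}\mu(Y)$ for all $P$, $Y$ and positive $n$ in the range. This is \eqref{e:spread}.

For $g^{-1}$, a kick acts near the starting point of a step instead of near its endpoint, and it translates by $-v_b$. We therefore take $x,g^{-1}x,\dots,g^{-(n-1)}x$ as the orbit. Lemma~\ref{l:private} holds with the same proof: the marked point does not depend on its own kick, and the later positions are volume-preserving functions of that kick. In the estimate for $Z$, the target is now the $10\rho_{i+1}$-ball around the marked point, at the return time. Lemmas~\ref{l:geom}(a) and~\ref{l:count} apply equally to $g^{-1}$, and the rest is unchanged.
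\end{proof}

\begin{lemma}\label{l:return}
There is $c>0$ such that, with overwhelming probability as $\sigma\to0$,
\[
\mu\{x:\ d(g^nx,x)\le\sigma\text{ for some }0<|n|\le\log^{3/2}(1/\sigma)\}\le\sigma^c.
\]
\end{lemma}

\begin{proof}
By invariance of $\mu$, it suffices to obtain such a bound for each positive $n$. Let $k=\lfloor\log(1/\sigma)/(2\log\Lambda)\rfloor$. If $d(x_n,x)\le\sigma$, then $d(x_{t+n},x_t)\le\sigma^{1/2}$ for $t\le k$. So the set of such $x$ is covered by $C^n$ sets $B_k(\cdot,\varepsilon_0)$, one for each itinerary of length $n$ through a fixed partition of diameter $\varepsilon_0/2$. Its measure is at most $C^{n+1}e^{-\alpha k}$. This is at most a positive power of $\sigma$ when $n\le c_1\log(1/\sigma)$, for a small $c_1>0$.

For larger $n$, take the smallest $\delta$ with $N(\delta)\le c_1\log(1/\sigma)$. Apply \eqref{e:spread} with $\gamma=\frac12$, taking for $Y$ the union of the elements within distance $\sigma$ of $P$. Summing over $P$ gives the bound $\delta^{\gamma'}+C\delta^{d-1/2}$.
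\end{proof}

The last proof in this section uses the matrix Bernstein inequality \cite[Theorem~1.6]{Tr} in the following form. If $X_1,\dots,X_k$ are independent centered $D\times D$ matrices with $\|X_i\|\le R$, then
\begin{equation}\label{e:bernstein}
\PP\Big(\Big\|\sum X_i\Big\|\ge t\Big)\le2D\exp\Big(-\frac{t^2/2}{kR^2+Rt/3}\Big).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p:smooth}]
Choose $\rho$ such that $a=\rho^{r+1}$ is comparable to $\bar\delta^{1/2}$, and a dyadic $\sigma$ comparable to $\rho^{1/2}$. Fix $\gamma$ so small that $\Theta=\delta^{-2\gamma}\le\rho^{-1/8}$. In this proof, exponents $c$ may depend on $\Gamma$. Put $N=N(\delta)$ and
\[
\Delta=\|w\circ g^N-w\|^2+\|w\circ g^{-N}-w\|^2 .
\]
Fix a layer of radius $\rho$, with the factorization \eqref{e:factor}, and let
\[
\psi^+=w\circ g^N\circ G_1,\qquad\psi^-=w\circ g^{-N}\circ G_1\circ h .
\]
Summing over the balls of the layer, we have
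\begin{equation}\label{e:true}
\sum_b\int_{\frac12b}|\psi^+(y+v_b)-\psi^-(y)|^2\,dy\le\|w\circ g^N-w\circ g^{-N}\|^2\le2\Delta .
\end{equation}
We will show that the left side hardly changes when each $v_b$ is replaced by an independent vector $v$ with the same law.

Group the balls according to the element of $\cP_\sigma$ containing their center. There are at most $C\sigma^{-d}$ groups, each with at most $C(\sigma/\rho)^d$ balls. For a group $Q$, let $g_Q$ be $g$ with the kicks of $Q$ removed. For $b\in Q$ and $y\in b$, put $T^\pm y=g_Q^{\pm N}(G_1y)$. Let $Y_b^\pm$ be the union of those $P\in\cP_\delta$ for which
\[
\mu\{y\in b:T^\pm y\in P\}>\Theta\mu(b)\mu(P).
\]
Then $\mu(Y_b^\pm)\le1/\Theta$. On $b$, define $S^\pm w=(w1_{M\setminus Y_b^\pm})\circ T^\pm$. These linear operators do not depend on the kicks of $Q$, and
\begin{equation}\label{e:deloc}
\|1_bS^\pm w\|^2\le\Theta\mu(b)\|w\|^2\qquad\text{for all $\cP_\delta$-measurable }w.
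\end{equation}

By (i), $\psi^+(y)=w(T^+y)$ unless the forward orbit of $G_1y$ returns within $C\sigma$ of its starting point in at most $N$ steps. The same holds for $\psi^-$ and the backward orbit of $G_1hy$. Lemma~\ref{l:return} bounds the measure of these exceptional points. Among the other points of $b$, those with $T^\pm y\in Y_b^\pm$ have measure at most $C\mu(b)(\delta^{\gamma'}+\delta^{\gamma})$, by \eqref{e:spread}. So, with overwhelming probability,
\begin{equation}\label{e:agree}
\psi^\pm=S^\pm w\quad\text{on the balls of the layer, off a set of measure }\delta^c\text{ independent of }w .
\end{equation}

On $\cP_\delta$-measurable functions, consider the bilinear forms
\[
X_b(w,w')=\int_{\frac12b}\big[S^+w(y+v_b)-\EE_vS^+w(y+v)\big]\,S^-w'(y)\,dy .
\]
Conditionally on the kicks outside $Q$, the forms $X_b$, $b\in Q$, are independent and centered. By \eqref{e:deloc}, their norms are at most $C\Theta\rho^d$. Apply \eqref{e:bernstein} with $D\le C\delta^{-d}$ and $t=\rho^{1/4}\sigma^d$. The fraction in the exponent is at least
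\[
c\rho^{1/2}(\sigma/\rho)^d\Theta^{-2}\ge c\rho^{-1/4}.
\]
Summing over the groups, we get $\|\sum_bX_b\|\le C\rho^{1/4}$ with overwhelming probability.

Now expand the square in \eqref{e:true}. By the last bound and \eqref{e:agree}, replacing $v_b$ by $v$ and averaging changes the cross term by $O(\delta^c)$. It changes the term $\psi^+(y+v_b)^2$ by $O(a/\rho)$, because $0\le\psi^+\le1$. Therefore, for all $w$ at once,
\[
\sum_b\EE_v\int_{\frac12b}|\psi^+(y+v)-\psi^-(y)|^2\,dy\le2\Delta+C\delta^c .
\]
Replace $\psi^+$ by $w\circ G_1$ and $\psi^-$ by $w\circ G_1\circ h$. The squared $L^2$ errors add up to $\Delta$. By Jensen's inequality,
\[
\sum_b\int_{\frac12b}\big|\EE_vw(G_1(y+v))-w(G_1(y+v_b))\big|^2\,dy\le9\Delta+C\delta^c .
\]
The function $y\mapsto\EE_vw(G_1(y+v))$ is $(C/a)$-Lipschitz. Every element of $\cP_{\bar\delta}$ lies in $G_1(\frac12b+v_b)$ for some ball $b$ in one of the $J$ layers. Summing over the layers gives
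\[
\|w-E_{\bar\delta}w\|^2\le18J\Delta+C\delta^c+C(\bar\delta/a)^2,
\]
which is \eqref{e:smooth} with $C_0=18J$.
\end{proof}

This finishes the proof of Theorem~\ref{t:finite}.

\section{Generic maps with a dominated splitting}\label{s:generic}

\subsection{Statement of results}

\subsubsection{Local result}
We keep $f$, $r$, $\cV$ and $H$ from Section~\ref{s:random}.

\begin{mtheorem}\label{t:local}
There is $f_0\in\cV$ such that $H\circ f_0$ is ergodic with positive probability.
\end{mtheorem}

\subsubsection{Global result}
Let $\mathcal{DS}$ be the open subset of $\Diff^\infty_\mu(M)$ consisting of the maps with a dominated splitting.

\begin{mtheorem}\label{t:global}
The ergodic maps form a dense $G_\delta$ subset of $\mathcal{DS}$ in the $C^\infty$ topology.
\end{mtheorem}

\begin{remark}
The lower bound on $r$ in \eqref{e:r} depends on $f$, and it is needed only in Step~1 below. It is the reason for stating Theorem~\ref{t:global} in class $C^\infty$.
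\end{remark}

\subsection{Proof of local result}
Suppose that $g=H\circ f_0$ has an ergodic component $A$ with $0<\mu(A)<1$. We will find a kick $h_{b,v}$ such that $n(g\circ h_{b,v})<n(g)$. Pushing some points across the boundary of $A$ is not enough, because they might come back to $b$ and be pushed across again. The proof has three steps.

\smallskip\noindent\emph{Step 1.} We find a point on the boundary of $A$ whose orbit visits many separated places.

\smallskip\noindent\emph{Step 2.} Near one of these places, we join the first visit of an orbit outside $A$ to the last visit of an orbit in $A$. No invariant set close to $A$ survives this kick.

\smallskip\noindent\emph{Step 3.} We show that the kick creates no new components.

\medskip\noindent\textbf{Step 1.}
We use the Yomdin--Gromov reparametrization theorem \cite{Yom,Gr} in its form for dynamical balls (see \cite{Bu}). If $g$ is $C^r$ and $\Lambda$-Lipschitz, with $\Lambda\ge2$, there are $\varepsilon_1,C>0$ such that every $B_n(x,\varepsilon_1)$ is covered by the images of at most $C\Lambda^{2dn/r}$ maps $\psi:[0,1]^d\to M$ of class $C^1$ satisfying $\|D(g^t\circ\psi)\|\le1$ for $1\le t\le n$.

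For a scale $\eta$, put $\ell=\lfloor\log(1/\eta)/(2\log\Lambda)\rfloor$.

\begin{lemma}\label{l:boundary}
Let $g\in\cU$ be of class $C^r$ and let $0<\mu(A)<1$. There is $m_1$ such that, for every $\nu\in(0,1/(2\log\Lambda)]$ and all small $\eta$, some point $z$ has the following properties.
\begin{enumerate}[(a)]
\item Exactly half of the volume of the ball $B(z,\eta)$ lies in $A$.
\item More than $\ell/m_1$ of the points $z_t$, $|t|\le\ell$, are at mutual distances greater than $\eta^\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varphi_\eta(z)$ be the proportion of $A$ in $B(z,\eta)$. This function is continuous, and it tends to $1_A$ in $L^1$. Let $m_1$ be the integer given by Lemma~\ref{l:count} for $\varepsilon=\varepsilon_1/2$ and $\kappa=\alpha/10$. Write $d_\ell(x,y)=\max_{|t|\le\ell}d(x_t,y_t)$.

Suppose the conclusion fails along a sequence $\eta\to0$. Apply Lemma~\ref{l:count} to the points $z_{-\ell-1}$, with $n=2\ell+1$, $R=\eta^\nu$ and $X=\emptyset$. It shows that $\{\varphi_\eta=\frac12\}$ is covered by at most $Ce^{\alpha\ell/4}$ balls of $d_\ell$-radius $\varepsilon_1/2$. For such a ball, with center $z^i$, put
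\[
u_i(x)=\min\big\{1,\big(2-2d_\ell(x,z^i)/\varepsilon_1\big)_+\big\}.
\]
Then $|\nabla u_i|\le C\max_{|t|\le\ell}\|Dg^t\|$ almost everywhere. By \eqref{e:r}, the support of $u_i$ is covered by the images of $Ce^{\alpha\ell/4}$ maps $\psi$ with $\|D(g^t\circ\psi)\|\le1$ for $|t|\le\ell$.

Let $1\ge\lambda_1\ge\dots\ge\lambda_d$ be the singular values of $D\psi$ at a point. At its image, $\|Dg^t\|\lambda_d\le1$. By Lemma~\ref{l:geom}(b),
\[
\max_{|t|\le\ell}\|Dg^t\|\cdot|\det D\psi|\le\lambda_1\cdots\lambda_{d-1}\le Ce^{-\alpha\ell}.
\]
The area formula now shows that $u=\max_iu_i$ satisfies $\int(u+|\nabla u|)\,d\mu\le Ce^{-\alpha\ell/2}$.

Since $u=1$ on the boundary of $\{\varphi_\eta>\frac12\}$, the function $(1-u)1_{\{\varphi_\eta>1/2\}}$ is Lipschitz, with gradient bounded by $|\nabla u|$ almost everywhere. These functions tend to $1_A$ in $L^1$, and their gradients tend to zero in $L^1$. As $M$ is connected, $1_A$ is constant. This is a contradiction.
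\end{proof}

\noindent\textbf{Step 2.}
Call $g=H\circ f_0$ \emph{good} if the conclusions of Propositions~\ref{p:spread} and~\ref{p:smooth} hold at all sufficiently small scales, for each rational $\gamma$ and for our fixed $\Gamma$. This happens almost surely. A good map is tame.

\begin{lemma}\label{l:join}
Let $g$ be good, let $A$ be $g$-invariant with $0<\mu(A)<1$, and let $K>0$. There are $\nu,C_1>0$ such that the following holds for all small $\eta$. There are a kick ball $b$ of radius $\rho\le\eta^\nu$ and a ball $V\subset\{|v|\le\rho^{r+1}\}$ of radius at least $\eta^{C_1}$ such that, for $v\in V$, the map $g'=g\circ h_{b,v}$ has no $(K,s)$-regular invariant set $A'$ with $\mu(A\triangle A')\le\rho^{1/2}$.
\end{lemma}

\begin{proof}
We may take $A$ strictly invariant. Let $N=N(\eta)$ and $L=\lfloor\log^2(1/\eta)\rfloor$. The ratio $N/\ell$ is bounded, so we can fix an integer $k$ with $k\ell/m_1>4N+2$ for all small $\eta$. Since $m_1$ does not depend on $\nu$, we may now choose $\nu$ small enough that Lemma~\ref{l:boundary} applies and the radii
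\[
R_0=\tfrac13\eta^\nu,\qquad R_{i+1}=R_i^{r+2}
\]
satisfy $R_k>\eta^{1/2}$. Take $z$ from that lemma and put $B=B(z,\eta)$. Let $\mathcal Z$ be the separated set of points $z_t$ that the lemma provides.

Call $x\in B$ \emph{safe} if $d(x_t,\mathcal Z)>R_0$ for $N\le|t|\le L$. By \eqref{e:spread} at scale $\eta$, with $\gamma<\nu$, the unsafe points form a fraction at most $\eta^c$ of $B$.

\smallskip\noindent\emph{Choice of the kick.}
Consider the annuli
\[
\{R_{i+1}<d(\cdot,\zeta)\le R_i\},\qquad \zeta\in\mathcal Z,\quad 0\le i<k .
\]
They are disjoint, and there are more than $4N+2$ of them. So for any $x\in B\setminus A$ and $y\in B\cap A$, some annulus contains none of the points $x_t,y_t$ with $|t|\le N$. Both orbit segments visit its inner ball, because they stay within $\Lambda^\ell\eta\le\eta^{1/2}$ of the orbit of $z$ for $|t|\le\ell$. Let $t_1\in[-N,N]$ be the time of the first visit of $x$ to that ball, and $t_2\in[-N,N]$ the time of the last visit of $y$.

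There are $O(\log^3(1/\eta))$ choices for the annulus and the two times. Hence, for one choice $(\zeta,i,t_1,t_2)$, the sets $X_0\subset B\setminus A$ and $Y_0\subset B\cap A$ of points compatible with it both have measure at least $c\mu(B)/\log^3(1/\eta)$. Put $X=g^{t_1}X_0$ and $Y=g^{t_2}Y_0$, and let $X^*,Y^*$ be the images of the safe points of $X_0,Y_0$. All these sets lie within $R_{i+1}$ of $\zeta$.

Choose a kick ball $b$ of radius $\rho\in(R_i/8,R_i/4]$ with $\zeta\in\frac14b$. It lies within $R_i$ of $\zeta$. By construction,
\begin{equation}\label{e:avoid}
g^{-t}X^*\cap b=\emptyset\quad\text{and}\quad g^tY^*\cap b=\emptyset\qquad\text{for }1\le t\le L-N .
\end{equation}

Membership in $X$ or $Y$ is decided by membership in $A$, and by the positions of the iterates of order at most $2N$ relative to three balls. Since $A$ is regular, each of $X,Y$ differs from a $\delta$-set by measure at most $C\delta^s+CN\Lambda^{2N}\delta$. This is less than $\eta^{d+1}$ for $\delta=\eta^{K_2}$, where $K_2$ is a large integer. The sets $X\setminus X^*$ and $Y\setminus Y^*$ have measure $O(\eta^{d+c})$. So each of $X^*,Y^*$ has density $1-o(1)$ in some element of $\cP_\delta$.

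It follows that there are balls $B_1,B_2$ in the chart of $b$, of a common radius $R$ comparable to $\eta^{K_2}$, in which $X^*$ and $Y^*$ respectively have density $1-o(1)$. Write $B_2=B_1+v_0$, and let $V$ be the ball of radius $R^2$ around $v_0$. For $v\in V$ we have $|v|\le CR_{i+1}\le\rho^{r+1}$, so the kick $h_{b,v}$ is defined. A fraction $1-o(1)$ of the points $x\in B_1$ satisfy $x\in X^*$ and $x+v\in Y^*$. For these points, \eqref{e:avoid} gives
\begin{equation}\label{e:orbit}
(g')^{-n}x=g^{-n}x\notin A,\qquad (g')^nx=g^n(x+v)\in A\qquad(1\le n\le L-N).
\end{equation}

\smallskip\noindent\emph{No invariant set near $A$ survives.}
Suppose $A'$ is as in the statement, and let $D=A\triangle A'$. This set is regular, with constants independent of $\eta$. Choose an integer $K_3>K_2$ such that $\mu(D\triangle D^\delta)\le R^{d+1}$ for $\delta=\eta^{K_3}$. Then $\mu(D^\delta)\le2\eta^{\nu/2}$, and $n=N(\delta)$ is less than $L-N$.

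Apply \eqref{e:spread} to $g$ at this scale, with a rational $\gamma<\nu/(2K_3)$ and with target $D^\delta$. We get
\[
\mu(B_1\cap g^nD)=o(R^d),\qquad\mu(B_2\cap g^{-n}D)=o(R^d).
\]
So for a set of $x$ of positive measure, neither of the two points in \eqref{e:orbit} lies in $D$. For these $x$ we have $(g')^{-n}x\notin A'$ and $(g')^nx\in A'$. This contradicts the invariance of $A'$.
\end{proof}

\noindent\textbf{Step 3.}
The kick in Lemma~\ref{l:join} depends on $H$. We therefore need tameness to hold uniformly for most kicks.

\begin{lemma}\label{l:uniform}
Fix $f_0\in\cV$. Almost surely there is $\delta_0>0$ such that $g=H\circ f_0$ is $\delta_0$-tame and the following holds for all small $\rho$. For every kick ball $b$ of radius $\rho$, the map $g\circ h_{b,v}$ is $\delta_0$-tame for all $v$ outside a set of Lebesgue measure at most $\exp(-\log^2(1/\rho))$.
\end{lemma}

\begin{proof}
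Let $\delta_\rho=\exp(-\sqrt{\log(1/\rho)})$. For small $\rho$ we have $f_0\circ h_{b,v}\in\cV$, so Propositions~\ref{p:spread} and~\ref{p:smooth} apply to $g\circ h_{b,v}$. For fixed $(b,v)$, the probability that one of the two inequalities defining tameness fails at some scale $\delta\le\delta_\rho$ is at most $\exp(-\log^3(1/\rho))$. There are $O(\rho^{-d})$ balls of radius $\rho$. Fubini's theorem, Markov's inequality and the Borel--Cantelli lemma give the assertion for these scales.

Choose $\delta_0$ such that $g$ satisfies the two inequalities, without doubled errors, for all $\delta<\delta_0$. If $\delta_\rho<\delta<\delta_0$, the iterates of $g$ and $g\circ h_{b,v}$ of order $\pm N(\delta)$ agree off a set of measure $CN(\delta)\rho^d$. This is $o(\delta^{d+1})$ as $\rho\to0$, uniformly in this range of $\delta$. So $g\circ h_{b,v}$ satisfies the inequalities with doubled errors.
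\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:local}]
Let $n_*$ be the least integer such that $\PP(n(H\circ f_0)=n_*)>0$ for some $f_0\in\cV$. It exists by Theorem~\ref{t:finite}. Fix such an $f_0$, and suppose that $n_*\ge2$.

Consider a good realization $g$ with $n(g)=n_*$ for which Lemma~\ref{l:uniform} holds. Let $K=K(\delta_0)$ and $m_0=m_0(2K,\delta_0)$ be given by Lemma~\ref{l:tame}, and let $A$ be an ergodic component of $g$. For small $\eta$, take $b$ and $V$ from Lemma~\ref{l:join}. The volume of $V$ is at least a power of $\eta$, and $\rho\le\eta^\nu$. So the set $V'$ of those $v\in V$ for which $g\circ h_{b,v}$ is $\delta_0$-tame has positive measure.

We claim that, for small $\eta$,
\begin{equation}\label{e:drop}
n(g\circ h_{b,v})<n_*\qquad\text{for all }v\in V'.
\end{equation}
If not, there are a sequence $\eta\to0$ and corresponding $\delta_0$-tame maps $g'=g\circ h_{b,v}$ with at least $n_*$ ergodic components. These components are $(K,s)$-regular and have measure at least $m_0$. The indicators of $(K,s)$-regular sets form a totally bounded subset of $L^1$. Along a subsequence, the ergodic decompositions therefore converge to a partition of $M$ into at least $n_*$ sets of positive measure.

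A $g'$-invariant set $A'$ satisfies $\mu(A'\triangle g^{-1}A')\le\mu(b)$, so the limit sets are $g$-invariant. They must be the $n_*$ ergodic components of $g$. In particular, there are $g'$-invariant sets $A'$ such that $D=A\triangle A'$ has measure tending to zero. Lemma~\ref{l:tame}(b), applied to $g$ and $D$, gives
\[
\mu(D)^2\le\mu(D\setminus g^{-1}D)\le\mu(b)\le C\rho^d .
\]
Since $d\ge2$, we get $\mu(D)\le\rho^{1/2}$ for small $\eta$. This contradicts Lemma~\ref{l:join} and proves \eqref{e:drop}.

Thus, with positive probability, there is a kick ball $b$ such that, for a set of $v$ of positive measure,
\[
f_0\circ h_{b,v}\in\cV\qquad\text{and}\qquad n(H\circ f_0\circ h_{b,v})<n_* .
\]
There are countably many kick balls. The function $n(\cdot)$ is Borel, being the trace of the strong limit of the ergodic averages. By Fubini's theorem, some fixed pair $(b,v)$ has the displayed properties with positive probability. This contradicts the minimality of $n_*$. Hence $n_*=1$.
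\end{proof}

\subsection{Proof of global result}

\begin{proof}[Proof of Theorem~\ref{t:global}]
For $\varphi\in C(M)$ and $\varepsilon>0$, let $\mathcal O(\varphi,\varepsilon)$ be the set of volume-preserving homeomorphisms $g$ such that
\[
\Big\|\frac1n\sum_{t=0}^{n-1}\varphi\circ g^t-\int\varphi\,d\mu\Big\|<\varepsilon\qquad\text{for some }n .
\]
This set is open in the $C^0$ topology. The norm above is at least the norm of the projection of $\varphi-\int\varphi\,d\mu$ on the invariant functions, and converges to it as $n\to\infty$. So the ergodic maps are exactly those that lie in $\mathcal O(\varphi,1/k)$ for all $k$ and all $\varphi$ in a countable dense subset of $C(M)$. By Baire's theorem, it remains to show that each $\mathcal O(\varphi,\varepsilon)\cap\mathcal{DS}$ is dense in $\mathcal{DS}$.

Let $f\in\mathcal{DS}$. Any $C^\infty$ neighborhood of $f$ contains the smooth maps of a $C^r$ ball around $f$, for some $r$ that we may take to satisfy \eqref{e:r}. Choose $\cV$ and $\rho_0$ small enough that all the maps $H\circ f_0$ lie in the interior of this ball. By Theorem~\ref{t:local}, one of them is ergodic, and so belongs to $\mathcal O(\varphi,\varepsilon)$. Keeping only finitely many layers of $H$ gives $C^\infty$ volume-preserving maps that converge to it in $C^r$. They eventually lie both in the given neighborhood and in $\mathcal O(\varphi,\varepsilon)$.
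\end{proof}

\end{document}
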